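\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill$\Box$}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\GL}{\mathrm{GL}}

\title{Descent of affine buildings with arbitrary minimal angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let a bounded group of semilinear automorphisms act on the Bruhat--Tits building of a simple algebraic group, and suppose that the action admits a Tits diagram. We prove that the fixed point set contains an affine building with the expected boundary, whatever the minimal angle and the relative rank. The proof uses no classification. It also shows that every reductive group over a Henselian valued field of arbitrary rank has a valued root datum, and hence a building.
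\end{abstract}

\section{Introduction}

Suppose that a bounded group acts on an affine building, and that the simplices at infinity which it stabilizes form a spherical building. The descent problem asks for an affine building with this boundary. For Galois groups this is the existence problem for Bruhat--Tits buildings, to which Tits conjectured a positive answer over complete fields \cite[p.~173]{Tit86}.

In tame situations one can take the fixed point set itself \cite{BT84,Rou,PY}, but in general this set is too large. M\"uhlherr, Struyve and Van Maldeghem \cite{MSV} found a building inside it when the minimal angle of the Tits diagram exceeds $\pi/3$. Struyve \cite{Str} treated the angle $\pi/3$ in relative rank one, where he obtained a tree as a quotient. He then settled Tits' conjecture, using the classification, the known classical cases, and separate arguments for four exceptional diagrams. Descent for smaller angles was left open.

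We remove both the condition on the angle and the condition on the rank for buildings of algebraic groups, and we obtain a convex subset rather than a quotient. The method also applies to valuations which are not real. For these, H\'ebert, Izquierdo and Loisel \cite{HIL} constructed the buildings of quasi-split groups. We treat all reductive groups.

As in \cite{MSV,Str}, the obstacle is that three apartments may enclose a triangle. We shrink finitely many triangles simultaneously, as far as possible. If they do not disappear, one can take them to be equilateral, so that their angles are at most $\pi/3$. On the other hand, the classification of bundles on the projective line shows that an angle which obstructs further shrinking is at least $\pi/2$.

The geometric framework, including the use of \cite{CL}, comes from \cite{MSV}, and equilateral triangles are central to \cite{Str}. Our use of eigenvalues of words is in the spirit of Parreau's theorem on elliptic groups \cite{Par03} and of the ultrametric joint spectral radius \cite{Bre}. Lemma~\ref{degree} is related to arguments for norm principles, see \cite{Gil}.

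\section{Statement of the main results}

Let $G$ be an algebraic group over a field $K$ with valuation $\omega$. A \emph{semilinear action} of a group $\Gamma$ on $G$ consists of an action on $K$ preserving $\omega$ (possibly the trivial one) and a compatible action on the Hopf algebra $K[G]$. It induces an action on the Bruhat--Tits building. As in \cite{MSV}, the action at infinity \emph{admits a Tits diagram} if the stable simplices form a thick subbuilding. In particular, every stable simplex then has a stable opposite.

\textbf{Main Result.} \emph{Let $K$ be complete for a nontrivial real valuation, let $G$ be an absolutely almost simple $K$-group, and let $X$ be its Bruhat--Tits building. Let $\Gamma$ act semilinearly on $G$, with bounded orbits on $X$, and suppose that the action on $X_\infty$ admits a Tits diagram. Then the fixed point set of $\Gamma$ in the completion of $X$ contains a convex $G(K)^\Gamma$-invariant subset which is an $\R$-building, and whose complete building at infinity is the fixed building $X_\infty^\Gamma$.}

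The group $\Gamma$ may be infinite, or finite of order divisible by the residue characteristic. For Galois groups the statement can also be deduced from \cite{Str} and Rousseau's embedding theorem (see \cite[Thm.~2.11]{MSV}). We use neither.

\textbf{Second Main Result.} \emph{Let $K$ be Henselian for a nontrivial valuation $\omega$ of arbitrary rank, and let $G$ be a connected reductive $K$-group. Then the root datum of $G(K)$ has a valuation in the sense of \cite[6.2.1]{BT72}, with values in $\omega(K^*)\otimes\Q$ and compatible with $\omega$.}

\textbf{Main Corollary.} \emph{In this situation the construction of \cite{HIL} yields an affine building in the sense of Bennett on which $G(K)$ acts. Thus Tits' conjecture holds for Henselian valuations of every rank.}

The algebraic nature of $X$ is used in an essential way. We do not treat buildings of mixed or non-algebraic classical type, exotic buildings of dimension two, or automorphisms involving special isogenies. Some of these are covered by \cite{MSV,Str} under the angle conditions of those papers.

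\section{Proof of the main result}

Sections~\ref{defs}--\ref{shrink} are algebraic and allow valuations of any rank. They lead to Proposition~\ref{key}, from which both main results are derived.

\subsection{Additional definitions and notations}\label{defs}

Let $L$ be a separably closed valued field, and let $G$ be a semisimple $L$-group with a semilinear action of $\Gamma$. Assume that $\Gamma$ stabilizes two opposite parabolic subgroups which are minimal among the stable ones. Let $M$ be their intersection. Then
\begin{equation}\label{aniso}
\text{$\Gamma$ stabilizes no proper parabolic subgroup of $M$.}
\end{equation}
Let $S$ be the central torus of $M$ whose cocharacters are the $\Gamma$-fixed central cocharacters of $M$, and put $E=X_*(S)\otimes\Q$. Since $\Gamma$ acts on the central cocharacters through a finite group, $M$ is the centralizer of $S$. Let $N$ be the normalizer of $S$ in $G(L)^\Gamma$.

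On each ray containing a nonzero weight of $S$ on $\mathrm{Lie}\,G$ take the shortest such weight, and let $\Phi$ be the resulting set. For $a\in\Phi$ let $\bU_a$ be the unipotent subgroup belonging to the ray of $a$. Put $U_a=\bU_a(L)^\Gamma$ and $M_a=\<M,\bU_a,\bU_{-a}\>$. The cocharacters of $S$ killed by all characters of $M_a$ form an infinite cyclic group. Let $\xi_a$ be its generator with $\<a,\xi_a\>>0$. For a point $w$ of $\bU_a$ and a scalar $c$ we write
\[ w_c=\xi_a(c)\,w\,\xi_a(c)^{-1}. \]

\begin{lemma}\label{mu}
The group $U_a$ acts simply transitively on the stable proper parabolic subgroups of $M_a$ other than $M\bU_a$. For $1\ne u\in U_a$ there are unique $u',u''\in U_{-a}$ such that $m(u)=u'uu''$ lies in $N$. This element fixes $\ker a\subset E$ and inverts $\xi_a$.
\end{lemma}
\proof
In the spherical building of the derived group of $M_a$, the simplex of $M\bU_a$ is a maximal stable simplex, and $\xi_a$ is its only fixed point. Hence no fixed segment starts at $\xi_a$, and all other fixed points are antipodal to $\xi_a$. As $\bU_a(L)$ is simply transitive on the antipodes, the first assertion follows. Now $u'$ and $u''$ are determined by $u'u(-\xi_a)=\xi_a$ and $u''\xi_a=u^{-1}(-\xi_a)$. The product interchanges $\pm\xi_a$, so it normalizes $M$ and $S$. It centralizes $\ker a$ because it lies in $M_a$.
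\qed

With $m=m(u)$ we have
\begin{equation}\label{rot}
m=u\,u''\,(m^{-1}u'm)=(mu''m^{-1})\,u'\,u,
\end{equation}
so $m(u')=m(u'')=m$. Also $m(u^{-1})=m^{-1}$.

Fix an algebraically closed valued extension $\Omega$ of $L$, with value group $\Lambda$, valuation ring $O$, maximal ideal $\fm$ and residue field $k$. Put $\widetilde N=N\cdot S(\Omega)$. For $t\in M(L)^\Gamma S(\Omega)$, the homomorphism $\chi\mapsto\omega(\chi(t))$ on $X^*(M)$ is $\Gamma$-invariant, so it is given by an element $\nu(t)\in E\otimes\Lambda$. Since $N/M(L)^\Gamma$ is finite and $\Lambda$ is a $\Q$-vector space, $\widetilde N$ acts on an affine space $\A$ under $E\otimes\Lambda$, with the natural linear parts and with such a $t$ translating by $-\nu(t)$.

The vector $\nu(m(u)^2)$ is a multiple of $\xi_a$ fixed by $m(u)$, hence zero. So $m(u)$ acts on $\A$ as a reflection. Its fixed hyperplane is the \emph{wall} of $u$. Let $\alpha_u$ be the affine function with linear part $a$ which vanishes on this wall, and put $\alpha_1=\infty$. The elements $w=u_c$, with $1\neq u\in U_a$ and $c\in\Omega^*$, are called \emph{root elements}. They are permuted by $\widetilde N$, and $w',w'',m(w),\alpha_w$ are defined for them by conjugation. In particular $\alpha_{u_c}=\alpha_u+\<a,\xi_a\>\omega(c)$.

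For $0<\varepsilon\in\Lambda$, \emph{coarsening at $\varepsilon$} means reducing $\omega$ modulo the largest convex subgroup not containing $\varepsilon$. All the above data pass to the quotient. The ring $O$ grows, the ideal $\fm$ shrinks, and the convex subgroup generated by $\varepsilon$ becomes archimedean.

Fix a faithful representation $V$ of $G$, with scalars extended to $\Omega$. For $w\in\bU_a(\Omega)$ write $w_c=1+\sum_{j\ge1}c^jw^{(j)}$ in $\mathrm{End}(V)$. An $O$-lattice $\cL\subset V$ is \emph{graded} if it is the sum of its intersections with the weight spaces $V_\chi$ of $S$. We then put $\overline V=\cL/\fm\cL$. The formula
\[ B(\mu,\mu')=\sum_\chi\dim V_\chi\,\<\chi,\mu\>\<\chi,\mu'\> \]
defines a positive definite $N$-invariant form on $E$.

For $\xi\in X_*(S)$ let $V_{\le l}$ be the sum of the weight spaces of $\xi$ of weight at most $l$, and let $\mathrm{pr}_l$ be the graded projection onto it. Put
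\[ f_\xi(g)=\prod_l\det\bigl(\mathrm{pr}_l\circ g|_{V_{\le l}}\bigr), \]
the product being over the integers $l$ with $0\neq V_{\le l}\ne V$. This polynomial has integral coefficients with respect to any graded lattice. If $t\in M$, and if $v_+-1$ strictly raises and $v_--1$ strictly lowers the weights of $\xi$, then
\begin{equation}\label{gauss}
f_\xi(v_+tv_-)=\lambda_\xi(t),
\end{equation}
where $\lambda_\xi$ is a character of $M$. Since $G$ acts with determinant one, $\<\lambda_\xi,\mu\>=-B(\xi,\mu)$ for $\mu\in E$.

\subsection{Consequences of anisotropy}

\begin{lemma}\label{elliptic}
If $n\in\widetilde N$ fixes a point of $\A$, then its eigenvalues on $V$ are units.
\end{lemma}
\proof
Some power of $n$ equals $ts$ with $t\in M(L)^\Gamma$, $s\in S(\Omega)$ and $\nu(ts)=0$. Decompose each representation of $M$ according to the valuations of the eigenvalues of $t$. These decompositions are defined over $L$, which is Henselian, and they are compatible with morphisms and tensor products. So they come from an element of $X_*(T)\otimes\Lambda$, for a maximal torus $T$ of $M$. The associated parabolic subgroup is canonical, hence $\Gamma$-stable. By \eqref{aniso} the element is central, so it equals $\nu(t)$. Thus all eigenvalues of $t$ on $V_\chi$ have valuation $\<\chi,\nu(t)\>=-\omega(\chi(s))$.
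\qed

We let $\Gamma$ act trivially on indeterminates.

\begin{lemma}\label{degree}
Let $t\in M(L(s))$ be fixed by $\Gamma$, and let $\rho\in\Lambda$. Then there is $\mu\in X_*(S)$ such that
\[ \<\chi,\mu\>=\sum_{\theta\in\Omega,\ \omega(\theta)>\rho}\mathrm{ord}_\theta\,\chi(t)\qquad\text{for all }\chi\in X^*(M). \]
\end{lemma}
\proof
Let $D\subset\mathbb P^1_L$ consist of $\infty$ and the points where $t$ is not regular. Let $D_1\subset D$ consist of the finite points $\theta$ with $\omega(\theta)>\rho$, and put $D_2=D\setminus D_1$. Both sets are $\Gamma$-stable. Glue the trivial $M$-torsors on $\mathbb P^1\setminus D_1$ and $\mathbb P^1\setminus D_2$ by means of $t$. This gives a $\Gamma$-equivariant torsor which is locally trivial for the Zariski topology.

By the theorem of Grothendieck and Harder \cite{Har}, such a torsor is induced from $\mathcal O(1)$ by a cocharacter $\mu$ of $M$. The Harder--Narasimhan filtrations of the associated vector bundles define, in the fibre at $\infty$, a $\Gamma$-stable parabolic subgroup of $M$ conjugate to that of $\mu$. So $\mu$ is central by \eqref{aniso}. The degrees of the associated line bundles give the stated formula, after changing the sign of $\mu$ if necessary. The formula shows that $\mu$ is fixed by $\Gamma$.
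\qed

A monomial $s^e$ of a polynomial $F=\sum F_es^e$ in $n$ variables is \emph{dominant at} $r\in\Lambda^n$ if $e$ is the only exponent minimizing $\omega(F_e)+\<e,r\>$.

\begin{lemma}\label{several}
Let $\Delta\ne0$ be an archimedean convex subgroup of $\Lambda$. Let $t\in M(L(s_1,\dots,s_n))$ be fixed by $\Gamma$, and let $\lambda\in X^*(M)$. Suppose that $\lambda(t)$ is a polynomial with a dominant monomial $s^e$ at some $r\in\Delta^n$. Then $e_n=\<\lambda,\mu\>$ for some $\mu\in X_*(S)$ which is killed by every character $\chi$ such that $\chi(t)$ is independent of $s_n$.
\end{lemma}
\proof
Write the functions $\chi(t)$, for $\chi$ in a basis of $X^*(M)$, as quotients of polynomials. Choose a further nonzero polynomial outside whose zero set $t$ is regular. After moving $r$ slightly in $\Delta^n$, each of these polynomials has a monomial which is dominant throughout a neighborhood of $r$. Taking differences of exponents defines a homomorphism $\chi\mapsto e(\chi)\in\Z^n$. We have $e(\lambda)=e$, and $e(\chi)_n=0$ if $\chi(t)$ is independent of $s_n$.

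As $\Delta$ is divisible and archimedean, there are $\rho\in\Delta$ and $z\in\Z^n$ such that $\rho z$ and $\rho z'$ both lie in that neighborhood, where $z'=z+(0,\dots,0,1)$. Substitute $s_i=s^{z_i}$ in $t$. By the theory of Newton polygons, the sum in Lemma~\ref{degree} is then $\<e(\chi),z\>$. Do the same for $z'$, and subtract the two cocharacters.
\qed

\subsection{Properties of triangles}

The next lemma expresses the fact that an equilateral triangle has angles at most $\pi/3$.

\begin{lemma}\label{triangle}
Let $w\in\bU_a(\Omega)$ be a root element, and let $\omega(c)>0$. Suppose that $m(w)$, $w_c$, $w'_c$ and $w''_c$ stabilize a graded lattice $\cL$. Let $\xi=\xi_0+\xi_a$ with $\xi_0\in X_*(S)\cap\ker a$. Then for every $h\in\GL(\overline V)$ the polynomial $s\mapsto f_\xi(h\,\overline{w_{cs}})$ has degree at most $\frac12B(\xi_a,\xi_a)$.
\end{lemma}
\proof
Put $\sigma=\xi_a(c)$ and $m=m(w)$. From $w=w'^{-1}mw''^{-1}$ and $m\sigma m^{-1}=\sigma^{-1}$ we get
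\[ \sigma^{-2}w_c\,\sigma^{2}=(w'_c)^{-1}\,\sigma^{-2}\,m\,(w''_c)^{-1}\in\GL(\cL)\,\sigma^{-2}\,\GL(\cL). \]
Choose a basis of $\cL$ consisting of weight vectors, with weights $p_i$ for $\xi_a$ and $q_i$ for $\xi$. Put $p_I=\sum_{i\in I}p_i$ and $P_j=\max_{|I|=j}p_I$. The minors of size $j$ of the right-hand side have valuation at least $-2\omega(c)P_j$. The $(I,J)$-minor of the left-hand side is $c^{-2(p_I-p_J)}$ times that of $w_c$. Hence $\overline{w_c}$ raises the weights of $\xi_a$ on $\bigwedge^j\overline V$ by at most $P_j$.

The Bruhat decomposition in the centralizer of $\xi_0$ in $\GL(\overline V)$ gives $\overline{w_c}=b_1\tau b_2$. Here $\tau$ is a permutation matrix, $b_1$ and $b_2$ do not raise the weights of $\xi_a$, and all three commute with $\xi_0$. Then $\tau$ satisfies the same bound as $\overline{w_c}$. So the integers $\delta_i=p_{\tau(i)}-p_i$ satisfy $\sum_{i\in J}\delta_i\le P_{|J|}$ for every $J$, and $\sum\delta_i=\sum p_i=0$. For the decreasing rearrangements, Abel summation gives $\sum\delta_i^2\le\sum\delta_i^{\downarrow}p_i^{\downarrow}$. By the Cauchy--Schwarz inequality,
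\[ \sum\delta_i^2\le\sum p_i^2=B(\xi_a,\xi_a). \]

Let $v_l$ generate the top exterior power of $\overline V_{\le l}$. As $b_2$ stabilizes the line $kv_l$, the vector $\overline{w_{cs}}\,v_l$ has degree at most $\sum_{q_i\le l}\delta_i$ in $s$. Summing over $l$ bounds the degree in question by
\[ -\sum q_i\delta_i=-\sum p_i\delta_i=\tfrac12\sum\delta_i^2 . \]
The first equality holds because $\tau$ preserves the weights $q_i-p_i$ of $\xi_0$, and the second because $\sum(p_i+\delta_i)^2=\sum p_i^2$.
\qed

\subsection{Shrinking the triangles}\label{shrink}

We use Shirshov's theorem \cite[\S4.2]{Row}: a finitely generated algebra over a commutative ring, satisfying a monic multilinear identity of degree $d$, is a finitely generated module if all words of length at most $d$ in the generators are integral. By the Amitsur--Levitzki identity it applies to $O$-subalgebras of $\mathrm{End}(V)$, with $d=2\dim V$.

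\begin{prop}\label{key}
Let $x\in\A$, and let $\Delta$ be an archimedean convex subgroup of $\Lambda$, possibly zero. Take finitely many nontrivial elements $u_i\in U_{a_i}$ with $\alpha_{u_i}(x)\in\Delta$, and finitely many $n_j\in N$ with $n_jx-x\in E\otimes\Delta$. Choose $c_i\in\Omega^*$ and $t_j\in S(\Omega)$ such that the wall of $w_i=(u_i)_{c_i}$ contains $x$, and such that $t_jn_j$ fixes $x$. Then some graded lattice is stabilized by all $w_i$, $m(w_i)$ and $t_jn_j$.
\end{prop}
\proof
Let $N_0$ be generated by the elements $m(w_i)$ and $t_jn_j$. It fixes $x$.

\emph{Step 1: the optimal size.} For $c\in O\setminus\{0\}$ consider the finite set consisting of
\begin{itemize}
\item the projections onto the weight spaces of $S$;
\item the given generators of $N_0$ and their inverses;
\item the \emph{components} $c^jw^{(j)}$, where $j\geq1$ and $w$ is one of $w_i,w_i',w_i''$.
\end{itemize}
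Consider the words of length at most $2\dim V$ in this set. A word without components is zero, an element of $N_0$, or such an element times a weight projection. Its nonzero eigenvalues are units by Lemma~\ref{elliptic}. Any other word is a positive power of $c$ times a fixed matrix. So there is a least value $\kappa=\omega(c)\ge0$ for which all these words have their eigenvalues in $O$. Fix such a $c$.

By Shirshov's theorem our set generates an $O$-algebra which is a finitely generated module. Hence it preserves a lattice $\cL$, necessarily graded. If $\kappa=0$ we are done. So suppose that $\kappa>0$. By minimality,
\begin{equation}\label{unit}
\text{some word containing a component has an eigenvalue in $O^*$.}
\end{equation}
Coarsen at $\kappa$ and extend $\cL$ to the new valuation ring. This preserves \eqref{unit}. It either changes nothing or kills $\Delta$, so we may now assume that $\kappa\in\Delta$.

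Let $\mathcal W$ be the set of $N_0$-conjugates of the $w_i,w_i',w_i''$. By \eqref{rot}, every $w\in\mathcal W$ has $w',w''\in\mathcal W$ and $m(w)\in N_0$, so Lemma~\ref{triangle} applies to it. The generators of $N_0$ are products of elements of $N$ and elements $t\in S(\Omega)$ with $\nu(t)\in E\otimes\Delta$. Therefore each $w_c$ with $w\in\mathcal W$ has the form $u_{c'}$, with $u$ in some $U_a$ and $\omega(c')\in\Delta$.

Let $H\subset\GL(\overline V)$ be the Zariski closure of the set of products of elements $\overline{w_{cs}}$, with $w\in\mathcal W$ and $s\in k$. It is a connected algebraic group, normalized by $S(k)$ and by the reduction of $N_0$.

Fix $w\in\mathcal W$, say $w\in\bU_a(\Omega)$. Choose $\xi_0\in X_*(S)\cap\ker a$ with $|\<b,\xi_0\>|>|\<b,\xi_a\>|$ for all $b\in\Phi\setminus\{\pm a\}$, and put $\xi=\xi_0+\xi_a$. The centralizers of $\xi$ and $\xi_0$ are $M$ and $M_a$. Also $B(\xi_0,\xi_a)=0$, because $m(w)$ fixes $\xi_0$ and inverts $\xi_a$.

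\emph{Step 2: for $h\in H$, the polynomial $f_\xi(h\,\overline{w_{cs}})$ is independent of $s$.} It suffices to treat products $h$ of generators, with indeterminate parameters. So we consider an element
\[ g=(v_1)_{s_1}\cdots(v_n)_{s_n}\in G(L[s_1,\dots,s_n]),\qquad v_i\in U_{b_i},\quad b_n=a, \]
and the polynomial $F=f_\xi(g)$. The polynomial to be studied is the reduction $\overline F$ of $F(c_1's_1,\dots,c_n's_n)$, for certain $c_i'$ with $\omega(c'_i)\in\Delta$.

Since $g(0)=1$, we can write $g=v_+tv_-$ in the big cell of $\xi$ over $L(s_1,\dots,s_n)$. By uniqueness $t$ is fixed by $\Gamma$, and $F=\lambda_\xi(t)$ by \eqref{gauss}. If $\chi$ is a character of $M_a$, then $\chi(t)$ is the value of $\chi$ on the $M_a$-component of $g$ in the big cell of $\xi_0$. The last factor of $g$ multiplies this component by a unipotent element, so $\chi(t)$ is independent of $s_n$.

Suppose that $\overline F$ involves $s_n$. Its Newton polytope then has a vertex $e$ with $e_n>0$, and Lemma~\ref{triangle} gives
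\[ 0<e_n\le\tfrac12B(\xi_a,\xi_a). \]
The monomial $s^e$ of $F$ is dominant at a suitable point of $\Delta^n$ close to $(\omega(c_i'))_i$. By Lemma~\ref{several}, $e_n=-B(\xi,\mu)$ for some $\mu\in X_*(S)$ killed by all characters of $M_a$. Thus $\mu\in\Z\xi_a$, and $e_n$ is a multiple of $B(\xi_a,\xi_a)$. This is a contradiction.

\emph{Step 3: the components are nilpotent.} Let $V'$ be the direct sum of the composition factors of $\overline V$ for the group generated by $H$, $S(k)$ and the reduction of $N_0$. On this group, $f_\xi$ has the same values whether it is computed on $\overline V$ or on $V'$. The image $H_1$ of $HS(k)$ in $\GL(V')$ is connected, and it acts semisimply by Clifford's theorem. So $H_1$ is reductive.

Let $v$ be the tensor product of generators of the top exterior powers of the spaces $V'_{\le l}$. Then $f_\xi(h)=\<v^*,hv\>$ for a linear form $v^*$ with $\<v^*,v\>=1$. The line $kv$ is stabilized by the parabolic subgroup of $H_1$ defined by $-\xi$, so its orbit is closed in projective space. Suppose that $\overline{w_{cs}}\,v$ has positive degree in $s$. Its leading coefficient is then proportional to $hv$ for some $h\in H$. So $f_\xi(h^{-1}\overline{w_{cs}})$ has positive degree, contrary to Step~2.

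Hence $\overline{w_{cs}}$ stabilizes every $V'_{\le l}$. As $\overline{w_{cs}}-1$ strictly raises the weights of $\xi$, it vanishes on $V'$. This holds for all $w\in\mathcal W$ and $s\in k$, so all components act as zero on $V'$. Every word containing a component therefore has nilpotent reduction, contradicting \eqref{unit}.
\qed

\subsection{A flat without triangles}\label{flat}

We turn to the situation of the Main Result. Let $L$ be a separable closure of $K$. We apply the preceding sections to the group of pairs consisting of an element of $\Gamma$ and an extension to $L$ of its action on $K$. This group has the same fixed elements and stable parabolic subgroups over $L$ as $\Gamma$ has over $K$.

Take $\Omega$ spherically complete with $\Lambda=\R$. The building $X_\Omega$ of the split group $G(\Omega)$ is then metrically complete \cite[\S7.5]{BT72}. For the moment we assume the following.
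\begin{itemize}
\item[(E)] $X$ is a convex $G(K)$-invariant subset of $X_\Omega$, and its complete building at infinity is the building of parabolic $K$-subgroups.
\end{itemize}
This is standard if $G$ is split, since $K$ is complete. The assumption is removed at the end of Section~\ref{building}.

The closure $\overline X$ of $X$ has the same boundary as $X$. Indeed, a ray of $\overline X$ starting in $X$ is a pointwise limit of rays of $X$ with the same origin and type. Two such rays can only branch at one of finitely many positive angles. So the approximating rays agree on longer and longer segments, and the limit lies in $X$.

Put $E_\R=E\otimes\R$. The flats of $X_\Omega$ whose boundary is the sphere of $E_\R$ form a product $\Pi_\Omega\times\A$. The group $\widetilde N$ acts on both factors, its action on $\A$ is that of Section~\ref{defs}, and $S(\Omega)$ acts trivially on $\Pi_\Omega$. The flats contained in $\overline X$ form a nonempty closed convex subset $\Pi\times\A$.

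The group $\Gamma$ acts on $\Pi\times\A$. It acts on $\A$ by translations, hence trivially, as it is bounded. By the Bruhat--Tits fixed point theorem $\Pi^\Gamma$ is nonempty. Moreover $\Pi^\Gamma$ contains no ray. Otherwise the sphere of $E_\R$ would bound a hemisphere of fixed points at infinity, whereas all fixed points near an interior point of a maximal stable simplex lie in that simplex.

\begin{lemma}\label{point}
There is a point $o\in\Pi^\Gamma$ fixed by $N$ such that every $1\neq u\in U_a$, for every $a\in\Phi$, fixes $\{o\}\times\{\alpha_u\ge0\}$ pointwise.
\end{lemma}
\proof
First impose these conditions for finitely many $n_j$ and $u_i$ only. Apply Proposition~\ref{key} with $\Delta=\R$. The group generated by $S(O)$ and the $w_i$, $m(w_i)$, $t_jn_j$ is bounded, so it fixes a point $y\in X_\Omega$.

Any fixed point $y$ of $S(O)$ lies in $\Pi_\Omega\times\A$. To see this, write $y=vy_0$, with $y_0\in\Pi_\Omega\times\A$ and $v$ in the unipotent radical of a parabolic subgroup with Levi factor $M$. Choose $s\in S(O)$ such that $\beta(s)-1$ is a unit for all absolute roots $\beta$ of that radical. Then $v^{-1}svs^{-1}$ fixes $y_0$. Factoring over the absolute root groups and using induction on the height, we find that $v$ fixes $y_0$.

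So $y=(z,x')$, and each $n_j$ fixes $z$. As $m(w_i)$ fixes $x'$, this point lies on the wall of $w_i$. Hence $u_i$ fixes a point $(z,x_i)$ with $x_i$ on its own wall. Now $u_i$ commutes with the subtorus of $S(\Omega)$ belonging to $\ker a_i$, which is transitive on that wall, and it fixes the point $\xi_{a_i}$ at infinity. So it fixes $\{z\}\times\{\alpha_{u_i}\ge0\}$.

The nearest point projection onto $\overline X$ commutes with $G(K)$. The distance to $\overline X$ is convex and bounded on $\{z\}\times\A$, hence constant. So the projection maps this flat onto a parallel flat $\{z'\}\times\A$, preserving the second coordinate. Thus $z'\in\Pi$ satisfies our finitely many conditions.

The points of $\Pi$ satisfying them form a closed convex $\Gamma$-invariant set, which therefore meets $\Pi^\Gamma$. We obtain a filtering family of nonempty closed convex subsets of $\Pi^\Gamma$. In a complete finite-dimensional CAT(0)-space, such a family has nonempty intersection unless the boundaries of its members have a common point \cite[Thm.~1.1]{CL}. Since $\Pi^\Gamma$ contains no ray, the lemma follows.
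\qed

\subsection{The union of the flats is an $\R$-building}\label{building}

Put $A=\{o\}\times\A$ and $Y=G(K)^\Gamma A$. This set is fixed pointwise by $\Gamma$. Its \emph{apartments} are the translates of $A$. By thickness and Lemma~\ref{mu}, all $U_a$ are nontrivial. So the elements $m(u)$ generate a finite reflection group $W$ on $E_\R$ with walls $\ker a$. As charts we take the translates of the identifications of $E_\R$ with $A$, composed with $W\ltimes E_\R$. We verify the axioms (A1)--(A5) and (TI) listed in \cite{MSV}. Axiom (A1) holds by construction.

Let $\fc^+,\fc^-$ be the two chambers at infinity of $A$ on a panel in $\ker a$, with $a$ positive on $\fc^+$. By Lemma~\ref{mu}, any third chamber of $X_\infty^\Gamma$ on this panel is
\begin{equation}\label{exchange}
\fc=u\,\fc^-=u'^{-1}\fc^+
\end{equation}
for some $1\ne u\in U_a$. By Lemma~\ref{point}, $u$ and $u'$ fix the two halves of $A$ bounded by their common wall. So each half lies in an apartment having $\fc$ at infinity. Induction along a gallery now gives:
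\begin{itemize}
\item[($*$)] For every sector $Q$ of $Y$ and every chamber $\fc$ of $X_\infty^\Gamma$, some apartment with $\fc$ at infinity contains the germ of $Q$. The same holds for a subsector in place of the germ.
\end{itemize}
We write $[y,\fc)$ for the union of the rays from $y\in Y$ to the points of $\fc$. It is a sector in every apartment containing $y$ and having $\fc$ at infinity.

\emph{Axiom (A2).} For $g\in G(K)^\Gamma$ the set $I=A\cap g^{-1}A$ is closed and convex, and $g$ preserves the types of segments in $X_\Omega$. Two vectors of $E_\R$ of the same type and length are $W$-conjugate, since a chamber of $W$ lies in a closed chamber of the absolute Weyl group. So the linear part of $g|_I$ sends each difference of points of $I$ to a $W$-conjugate. As $W$ is finite, it is the restriction of a single element of $W$.

\emph{Axiom (A4).} An apartment is determined by two opposite chambers at infinity, because $N$ stabilizes $A$. Hence an apartment sharing a chamber $\fc$ at infinity with $A$ has the form $vA$, where $v$ is a fixed element of the unipotent radical belonging to $\fc$. Such a $v$ is a product of elements of groups $U_a$ with $a$ positive on $\fc$, so it fixes a sector with direction $\fc$. Together with ($*$) this gives (A4).

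\emph{Axiom (A3).} Fix $y'\in Y$. Let $A_0$ be the set of $y\in A$ which lie in an apartment with $y'$. We show that $A_0$ is open, closed and nonempty. Let $y\in A_0$, say $y'\in[y,\fc_1)$. By ($*$), each sector germ of $A$ at $y$ lies in an apartment containing $[y,\fc_1)$. So $A_0$ is open.

By ($*$) and (A2), the germs at $y$ form a weak spherical building. So there is a chamber $\fc$ at infinity of $A$ such that $[y,\fc)$ and $[y,\fc_1)$ have opposite germs. The segment from $y'$ to $y$ then extends to a ray ending in $\fc$, whence $y\in[y',\fc)$. It follows that $A_0$ is the union of the finitely many closed sets $A\cap[y',\fc)$, with $\fc$ at infinity of $A$. These are nonempty by the proof of (A4). Hence $A_0=A$.

\emph{Axiom (A5).} Let $A,A',A''$ meet pairwise in half-apartments, and suppose that $A\cap A'$ and $A\cap A''$ are disjoint. Then all three half-apartments are bounded by walls of one direction $\ker a$. Fix a panel at infinity in this direction. We may assume that $A'$ contains $\fc^+$ at infinity and that $A''$ contains $\fc^-$. Then $A'$ and $A''$ share a third chamber $\fc$ on the panel. With $u$ as in \eqref{exchange} we get $A'=uA$ and $A''=u'^{-1}A$. Both contain the wall of $u$, a contradiction.

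By (A3) the set $Y$ is convex in $\overline X$, which also gives (TI). Its boundary contains $X_\infty^\Gamma$ by ($*$), and it is contained in $X_\infty^\Gamma$ because $\Gamma$ fixes $Y$. This proves the Main Result under assumption (E).

Finally, let $G$ be arbitrary, and let $K'$ be a finite Galois extension which splits it. Apply what we have proved to $G$ over $K'$ and the group $\mathrm{Gal}(K'/K)$, whose action admits a Tits diagram by \cite{BoT}. The resulting $Y\subset X_\Omega$ is the Bruhat--Tits building of $G$ over $K$, and it satisfies (E). This completes the proof of the Main Result.

\section{Existence of buildings over Henselian fields}

We now prove the Second Main Result and the Main Corollary. Passing to the adjoint group does not change the root groups, so we assume that $G$ is semisimple. Let $L$ be a separable closure of $K$, let $\Gamma=\mathrm{Gal}(L/K)$, and let $\Omega$ be an algebraic closure. Then $\Lambda=\omega(K^*)\otimes\Q$. By \cite{BoT}, the setting of Section~\ref{defs} applies: $S$ is a maximal split torus, $\Phi$ is the set of indivisible relative roots, and the $U_a$ are the root groups.

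Choose an origin $x_0\in\A$ and put $\varphi_a(u)=\alpha_u(x_0)$. If $2a$ is a root, put $\varphi_{2a}=2\varphi_a$ on $U_{2a}\subset U_a$. We have
\[ \alpha_{nun^{-1}}=\alpha_u\circ n^{-1}\quad(n\in N),\qquad \alpha_{u'}=\alpha_{u''}=-\alpha_u. \]
In particular $\varphi_a(tut^{-1})=\varphi_a(u)+\omega(a(t))$ for $t\in S(K)$, which is the compatibility with $\omega$. These identities give the axioms (V0), (V2), (V4) and (V5) of \cite[6.2.1]{BT72}. Writing $U_{a,r}=\{\varphi_a\ge r\}$, the remaining two are:
\begin{itemize}
\item[(V1)] each $U_{a,r}$ is a subgroup;
\item[(V3)] if $b$ is not a negative multiple of $a$, then $[U_{a,r},U_{b,s}]$ lies in the group generated by the $U_{pa+qb,\,pr+qs}$ with integers $p,q\ge1$.
\end{itemize}

\begin{lemma}\label{formula}
Suppose that $n\in\widetilde N$ fixes $x\in\A$ and induces on $E$ the reflection in $\ker a$. Then for $u\in U_a$ the valuation of $f_{\xi_a}(n^{-1}u)$ equals $B(\xi_a,a^\vee)\,\alpha_u(x)$, where $a^\vee$ is the coroot.
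\end{lemma}
\proof
For $u=1$ both sides are infinite. Otherwise write
\[ n^{-1}u=(n^{-1}u'^{-1}n)\,(n^{-1}m(u))\,u''^{-1}. \]
The middle factor translates $\A$ by $\alpha_u(x)a^\vee$. Now apply \eqref{gauss}.
\qed

Note that $B(\xi_a,a^\vee)>0$.

\subsection{The ultrametric inequality}

We have $\alpha_{u^{-1}}=\alpha_u$. Let $u,v\in U_a$ be nontrivial, with $\varepsilon=\varphi_a(v)-\varphi_a(u)\ge0$. Take $x$ on the wall of $u$, and put $n=m(u)$.

If $\varepsilon=0$, Proposition~\ref{key} with $\Delta=0$ gives a graded lattice stabilized by $u$, $v$ and $n$. So $f_{\xi_a}(n^{-1}uv)\in O$, and $\varphi_a(uv)\ge\varphi_a(u)$ by Lemma~\ref{formula}.

If $\varepsilon>0$, coarsen at $\varepsilon$. The proposition gives a graded lattice stabilized by $u$, $n$ and some $v_c$ with $\omega(c)<0$. So $v$ reduces to the identity, and
\[ f_{\xi_a}(n^{-1}uv)\equiv f_{\xi_a}(n^{-1}u)=1 \]
modulo the maximal ideal of the coarsened valuation. This ideal lies in the original one, so $\varphi_a(uv)=\varphi_a(u)$ for the original valuation. The same argument applies to $vu$. This proves (V1).

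\subsection{Commutators}

It suffices to prove (V3) for the commutator of nontrivial elements $u\in U_a$ and $v\in U_b$, with $r=\varphi_a(u)$ and $s=\varphi_b(v)$.

\emph{Independent roots.} Choose $x$ on the walls of both $u$ and $v$. By \cite{BoT}, $[u,v]$ is a product of elements of groups $U_{pa+qb}$, with one factor for each ray and the rays ordered by slope. We must show that $\alpha_w(x)\ge0$ for each factor $w$.

Suppose that $\alpha_w(x)=-\varepsilon<0$. Coarsen at $\varepsilon$ and apply Proposition~\ref{key} to $u,v,w$. We get a graded lattice stabilized by $u$, by $v$, and by an element $n=m(w_c)$ fixing $x$. The first factor of $[u,v]$ is the sum of those homogeneous parts of $[u,v]$ whose weights lie on the first closed ray. So it stabilizes the lattice, and by induction all factors do. Hence $n^{-1}w$ stabilizes the lattice, which contradicts Lemma~\ref{formula}.

\emph{Proportional roots.} The only nontrivial case is that of $u,v\in U_a$ with $1\neq z=[u,v]\in U_{2a}$. Suppose that
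\[ \varepsilon=\varphi_a(u)+\varphi_a(v)-\varphi_{2a}(z)>0. \]
Put $n=m(z)$ and $y=n^{-1}vn\in U_{-a}$. Then $\alpha_y=\alpha_v-2\alpha_z$, so $\alpha_u+\alpha_y=\varepsilon$. Coarsen at $\varepsilon$ and apply Proposition~\ref{key} to $u$ and $y$, at a point on the wall of $y$. We get a graded lattice $\cL$ stabilized by $y$, on which $u$ reduces to the identity.

Let $\dot u,\dot v,\dot y,\dot z\in\mathrm{End}(V)$ be the homogeneous parts of $u,v,y,z$ of weights $a,a,-a,2a$. They lie in $\mathrm{Lie}\,G$, and $\dot z=[\dot u,\dot v]\ne0$. We have $n=z'zz''$ with $z',z''\in U_{-2a}$, and $\pm3a$ are not roots. Comparing the parts of weight $a$ therefore gives $\dot v=\mathrm{Ad}(n)\dot y=[\dot z,\dot y]$. Since $[\dot u,\dot z]=0$, we obtain
\[ \dot z=[\dot u,[\dot z,\dot y]]=[\dot z,[\dot u,\dot y]]. \]
So $\mathrm{ad}[\dot u,\dot y]$ has the eigenvalue $-1$. This is impossible, because $[\dot u,\dot y]\in\fm\,\mathrm{End}(\cL)$.

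This proves (V3), and with it the Second Main Result.

\subsection{The building}

Embed $\Lambda$ in a Hahn product of copies of $\R$, as in \cite{HIL}. In \cite[\S\S4--6]{HIL} a space covered by apartments is attached to any valued root datum with a compatible action of $N$ on the model apartment. It is shown there that this space satisfies all axioms of a building (in the form given by \cite{BS}), except possibly the following one.
\begin{itemize}
\item[(CO)] Two sectors with the same base point and opposite germs lie in a unique apartment.
\end{itemize}
We have supplied the valuation and the action, so only (CO) remains.

Let $y$ be the base point, and let $\fc_0,\dots,\fc_l$ be a minimal gallery at infinity joining the directions of the two sectors. The corresponding germs at $y$ form a gallery between opposite chambers of the residue. So $\fc_0$ and $\fc_l$ are opposite, and consecutive germs are distinct.

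Suppose that an apartment, say the standard one, contains $y$ and has $\fc_0,\dots,\fc_i$ at infinity, but not $\fc_{i+1}$. Write $\fc_{i+1}=u\fc^-=u'^{-1}\fc_i$ with $u\in U_a$, as in \eqref{exchange}. By minimality of the gallery, $a$ is positive on $\fc_0,\dots,\fc_i$. If $\alpha_u(y)<0$, then $u'$ fixes a neighborhood of $y$ in the apartment, and the germs belonging to $\fc_i$ and $\fc_{i+1}$ coincide. Hence $\alpha_u(y)\ge0$. So the image of the apartment under $u$ contains $y$ and has $\fc_0,\dots,\fc_{i+1}$ at infinity.

By induction, $y$ lies in the unique apartment having $\fc_0$ and $\fc_l$ at infinity. This apartment contains both sectors, which proves (CO) and the Main Corollary.

\end{document}
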